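# Standing waves for a bistable equation with nonlocal diffusion: De Giorgi's conjecture in dimension four

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study steady states of a bistable reaction-diffusion equation in several space dimensions, where diffusion is given by a fractional Laplacian of order $1<\alpha<2$. We show that every stable steady state in $\mathbb R^3$ is constant or a planar standing wave. No bound on its energy is assumed. As a consequence, De Giorgi's conjecture holds in $\mathbb R^4$ for all these orders, without a hypothesis on the limits at infinity. The proof rests on a growth estimate for the total variation, a sign property of the long-range interaction between transition layers, and an intrinsic area bound for a smoothed interface.

## 1 Introduction

This paper concerns the equation
$$\partial_t u=D^\alpha_0u+f(u),\qquad x\in\mathbb R^n,\quad t>0,\tag{1.1}$$
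where $D^\alpha_0=-(-\Delta)^{\alpha/2}$ and $1<\alpha<2$. The function $f\in C^\infty(\mathbb R)$ is bistable: its zeros in $[-1,1]$ are $-1<a<1$, and
$$f'(-1)<0,\qquad f'(a)>0,\qquad f'(1)<0.\tag{1.2}$$
We call $f$ *balanced* if $\int_{-1}^1f=0$. The model case is $f(u)=u-u^3$.

For $n=1$ there is a traveling wave $U(x-ct)$ from $-1$ to $1$. It is unique up to translations and attracts all front-like initial data [1]. Its speed vanishes exactly when $f$ is balanced. In that case the *planar standing waves* $U(e\cdot x+b)$, with $|e|=1$ and $b\in\mathbb R$, solve
$$D_0^\alpha u+f(u)=0,\qquad |u|\le1\quad\text{in }\mathbb R^n.\tag{1.3}$$
A solution of (1.3) is *stable* if
$$\int|(-\Delta)^{\alpha/4}\xi|^2\,dx\ge\int f'(u)\xi^2\,dx$$
for all compactly supported Lipschitz functions $\xi$. We ask whether the uniqueness of the wave persists in higher dimensions, in the class of stable solutions and in the class of monotone solutions.

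Subsections 1.1 and 1.2 summarize what is known for classical and for fractional diffusion. Our results are stated in Subsection 1.3 and discussed in Subsection 1.4.

### 1.1 Classical Diffusion

For $\alpha=2$, De Giorgi conjectured that solutions with $\partial_{x_n}u>0$ are planar if $n\le8$. Ghoussoub and Gui [15] proved this for $n=2$, and Ambrosio and Cabré [2] for $n=3$. Savin [23] proved it for $n\le8$ under the additional hypothesis
$$\lim_{x_n\to\pm\infty}u(x',x_n)=\pm1\qquad\text{for all }x'\in\mathbb R^{n-1}.\tag{1.4}$$
Del Pino, Kowalczyk and Wei [13] constructed counterexamples for $n\ge9$.

To remove (1.4) one has to classify the stable solutions in $\mathbb R^{n-1}$. This was achieved only recently: in $\mathbb R^3$ in the preprints [8, 18], and up to $\mathbb R^7$ in the preprint [20].

### 1.2 Fractional Diffusion

Standing waves on the line were constructed by Cabré and Sire [5] and by Palatucci, Savin and Valdinoci [21]. Waves with nonzero speed are treated in [1, 10, 17]. We use the following fact from [5].

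**(W)** *For $n=1$, equation (1.3) has a nondecreasing solution with limits $\pm1$ if and only if $f$ is balanced. This solution $U$ is unique up to translations, and $U'>0$.*

The analogue of De Giorgi's conjecture in $\mathbb R^4$ is known for some orders $\alpha\le1$. Figalli and Serra [14] proved it for $\alpha=1$. For $\alpha<1$, Cabré, Cinti and Serra [4] reduced it to the flatness of stable nonlocal minimal cones in $\mathbb R^3$, and settled it for $\alpha$ close to $1$. Tsiamis [27] proved the flatness of these cones for $\alpha$ close to $0$.

Less is known for $1<\alpha<2$. Monotone solutions are planar for $n=2$ [5, 25], for $n=3$ [3], and for $n\le8$ if (1.4) holds [24]. Stable solutions have been classified for $n=2$. The unconditional statements in higher dimensions are formulated as conjectures in [4, Sections 1.3 and 1.4].

### 1.3 Main Results

**Theorem 1.1.** *Let $1<\alpha<2$, let $f$ be bistable in the sense of (1.2), and let $u$ solve (1.3).*

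1. *If $n=3$ and $u$ is stable, then $u\equiv\pm1$ or $u$ is a planar standing wave.*
2. *If $n=4$ and $\partial_{x_4}u>0$, then $u$ is a planar standing wave.*
3. *If $f$ is not balanced and $u$ is stable, then $u\equiv\pm1$, in every dimension $n$.*

Section 2 contains estimates valid in all dimensions. In $\mathbb R^3$ they show that the points near which $u$ is far from planar form finite, widely separated clusters. In Section 3 we replace the transition layers around one cluster by a smooth surface $\Sigma$. In Section 4 we state a stability inequality on $\Sigma$, deduce quadratic growth of its intrinsic area, and prove Theorem 1.1. The two longer estimates are proved in Appendices A and B.

### 1.4 Discussion

Parts 1 and 2 appear to be new for every $\alpha\in(1,2)$. Part 3 is a by-product; compare [19] for $\alpha=2$.

The difficulty is the number of transition layers. For $\alpha\le1$, stability bounds the number of layers in a ball of radius $R$, up to a logarithm [4, 14]. For $\alpha>1$, the bound in Lemma 2.2 still allows $R^{(\alpha-1)/(\alpha+1)}$ layers. Test functions must therefore follow individual layers, although the operator couples all of them.

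The main new step, Proposition 4.1, shows that this is possible. The interaction of one layer with all the others has a favorable sign, simply because $|u|\le1$, and the remaining errors can be absorbed. We need neither an equation for the mean curvature of the layers nor an analogue of the second order estimates of Wang and Wei [28].

Several ideas come from earlier work.

- The overall scheme follows Chan, Fernández-Real, Figalli and Serra [9], who treated the free boundary Allen–Cahn problem. It consists of isolating a cluster of bad balls, applying Pogorelov's area argument [22] around it, and using a logarithmic cutoff.
- Higher powers of the distance are used in Pogorelov's argument as in Castillon [6].
- Lemma 2.1 is a nonlocal form of the inequality of Sternberg and Zumbrun [26]. Lemma 2.2 applies the method of [11, 14, 16] at an intermediate scale.
- Interactions of alternating sign between sheets also occur for nonlocal minimal surfaces [7, 12].

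Our argument uses that $\Sigma$ is two-dimensional. It does not classify stable solutions for balanced $f$ in dimensions $4\le n\le7$.

## 2 Stable Steady States

After rescaling $x$ and $U$, equation (1.3) reads
$$\mathcal Lu=f(u),\qquad \mathcal Lu(x)=\mathrm{p.v.}\int(u(x)-u(y))K(x-y)\,dy,\qquad K(z)=|z|^{-n-\alpha}.$$
Until Subsection 4.2, $u$ is a stable solution. By standard regularity theory all its derivatives are bounded, and $\mathcal L\partial_iu=f'(u)\partial_iu$. Locally uniform limits of translates of $u$ are again stable solutions. The constants $c,C>0$ depend only on $n,\alpha,f$, unless indicated otherwise.

### 2.1 The Second Variation

Set $d\mu=|\nabla u|\,dx$ and $\nu=\nabla u/|\nabla u|$. In double integrals we write $K=K(x-y)$, $\nu_x=\nu(x)$, and so on. The *excess* in a set $B$ is
$$\mathcal E(B)=\iint_{B\times B}K|\nu_x-\nu_y|^2\,d\mu_x\,d\mu_y .$$
It is finite for bounded $B$, since $|\nabla u_x||\nabla u_y||\nu_x-\nu_y|^2\le|\nabla u_x-\nabla u_y|^2$.

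**Lemma 2.1.** *Let $\eta\ge0$ be Lipschitz with compact support. Then*
$$\iint K\eta_x\eta_y|\nu_x-\nu_y|^2d\mu_xd\mu_y\le\iint K(\eta_x-\eta_y)^2\,\nabla u_x\cdot\nabla u_y\,dx\,dy.\tag{2.1}$$
*Moreover $\int I\,d\mu\ge0$, where*
$$I(x)=\int K\Big[(\eta_x-\eta_y)_+^2-\tfrac12\eta_x^2|\nu_x-\nu_y|^2\Big]d\mu_y .$$
*If $0\le\chi\le1$ and $\chi=1$ near $x$, then*
$$I(x)\le\int K\chi_y\Big[(\eta_x-\eta_y)_+^2-\tfrac12\eta_x^2|\nu_x-\nu_y|^2\Big]d\mu_y+\eta_x^2\,\nu_x\cdot\int K(1-\chi_y)\nabla u_y\,dy.\tag{2.2}$$

*Proof.* Stability means that $Q(\xi)=\frac12\iint K(\xi_x-\xi_y)^2-\int f'(u)\xi^2$ is nonnegative. Test the equation for $\partial_iu$ with $\eta^2\partial_iu$ and sum over $i$. This gives
$$0\le Q(\eta|\nabla u|)=\tfrac12\iint K\Big[(\eta_x-\eta_y)^2\nu_x\cdot\nu_y-\eta_x\eta_y|\nu_x-\nu_y|^2\Big]d\mu_xd\mu_y,$$
which is (2.1). The bracket equals $(\eta_x-\eta_y)^2-\frac12(\eta_x^2+\eta_y^2)|\nu_x-\nu_y|^2$. By symmetry, $Q(\eta|\nabla u|)=\int I\,d\mu$.

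Finally $(\eta_x-\eta_y)_+\le\eta_x$, so the bracket in $I(x)$ is at most $\eta_x^2\,\nu_x\cdot\nu_y$. This gives (2.2). ∎

It is important that $\chi$ may be chosen separately for each $x$. If $B$ is a ball of radius $s$ and $x$ lies in the concentric ball of radius $s/2$, integration by parts gives
$$\Big|\int_{\mathbb R^n\setminus B}K(x-y)\nabla u(y)\,dy\Big|\le Cs^{-1-\alpha}.\tag{2.3}$$

### 2.2 Growth and Far-Field Behavior

We use the exponents
$$\beta=\frac2{1+\alpha},\qquad\gamma=\alpha+\beta-2=\frac{\alpha(\alpha-1)}{\alpha+1}>0,\qquad\vartheta=\frac{\alpha-1}3,$$
and set $\bar\mu(R)=\sup_x\mu(B_R(x))\le CR^n$.

**Lemma 2.2.** *For balls with arbitrary center and $R\ge1$,*
$$\mathcal E(B_R)\le CR^{-2}\mu(B_{4R})\qquad\text{and}\qquad\bar\mu(R)\le CR^{n-\beta}.$$

*Proof.* Apply (2.1) with $\eta=1$ on $B_R$, $\eta=0$ outside $B_{2R}$, and $|\nabla\eta|\le1/R$. The kernel $k=K(\eta_x-\eta_y)^2$ satisfies
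$$k+|x-y||\nabla_yk|\le CR^{-2}|x-y|^{2-n-\alpha}.$$
We estimate directly on $|x-y|<1$ and integrate by parts on $|x-y|>1$. Since $1<\alpha<2$, this gives $|\int k\,\nabla u_y\,dy|\le CR^{-2}$. We use this bound for $x\in B_{4R}$. For $x\notin B_{4R}$ we have $k=K\eta_y^2$, and we integrate first in $x$, using (2.3). The first estimate follows.

For a cube $P$ of side $s\le R$ we have $|\int_P\nabla u|\le Cs^{n-1}$ and
$$\mu(P)^2-\Big|\int_P\nabla u\Big|^2=\tfrac12\iint_{P\times P}|\nu_x-\nu_y|^2d\mu_xd\mu_y\le Cs^{n+\alpha}\mathcal E(P).$$
Cover $B_R$ by $C(R/s)^n$ disjoint cubes of this size. The Cauchy–Schwarz inequality, the first estimate and the covering bound $\bar\mu(CR)\le C\bar\mu(R)$ give
$$\bar\mu(R)\le CR^n/s+C\big(R^{n-2}s^\alpha\bar\mu(R)\big)^{1/2}.$$
Now take $s=R^\beta$. ∎

Let $\delta_0>0$ be so small that $f'(\tau)\le-c$ for $1-\delta_0\le|\tau|\le1$. Its value is fixed in Subsection 3.1. The *transition set* is
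$$Z=\{|u|\le1-\delta_0\}.$$

**Lemma 2.3.** *If $B_r(x)\cap Z=\emptyset$ and $r\ge1$, then*
$$1-|u(x)|\le Cr^{-\alpha}\qquad\text{and}\qquad|\nabla u(x)|\le Cr^{-1-\alpha}.$$
*In particular, $u\equiv\pm1$ if $Z=\emptyset$. Moreover, for $R\ge1$,*
$$\mu(B_R)\le C|Z\cap B_{2R}|+CR^{-\alpha}\bar\mu(R).\tag{2.4}$$

*Proof.* Suppose that $\xi$ is smooth and bounded, and that $|\mathcal L\xi+V\xi|\le b$ in $B_r$, where $V\ge c$. Let $\psi$ be smooth with $0\le\psi\le1$, equal to $0$ on $B_{1/2}$ and to $1$ outside $B_1$. Evaluating the equation at a positive maximum of $\pm\xi-\|\xi\|_\infty\psi(\cdot/r)$, we find
$$|\xi|\le C(r^{-\alpha}\|\xi\|_\infty+b)\qquad\text{in }B_{r/2}.$$

Assume $u>0$ in $B_r(x)$. The choice $\xi=1-u$ gives the first bound. Next take $\xi=\partial_i(\zeta(1-u))$, where $\zeta$ is a cutoff between $B_{r/4}(x)$ and $B_{r/2}(x)$. In $B_{r/8}(x)$ we have $|\mathcal L\xi-f'(u)\xi|\le Cr^{-1-\alpha}$. Hence
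$$|\nabla u(x)|\le Cr^{-\alpha}\Big(\sup_{B_{r/2}(x)}|\nabla u|+r^{-1}\Big).$$
Applying this twice gives the second bound, because $2\alpha>1+\alpha$.

By Kato's inequality, $\mathcal L|\nabla u|\le f'(u)|\nabla u|\le-c|\nabla u|+C\mathbf 1_Z$ in the sense of distributions. Test this with a cutoff $\zeta$ between $B_R$ and $B_{2R}$, and use $|\mathcal L\zeta|\le CR^{-\alpha}(1+|x|/R)^{-n-\alpha}$. This yields (2.4). ∎

### 2.3 Good and Bad Points

Given $\epsilon>0$, we call $x\in Z$ *bad* if $\mathcal E(B_{1/\epsilon}(x))\ge\epsilon$, and *good* otherwise.

**Lemma 2.4.** *If $\mathcal E(\mathbb R^n)=0$, then $u\equiv\pm1$ or $u$ is a planar standing wave. If $x_k$ is good for $\epsilon_k\to0$, then a subsequence of $u(x_k+\cdot)$ converges in $C^\infty_{\rm loc}$ to a planar standing wave.*

*Proof.* If the excess vanishes, then $\nabla u=|\nabla u|e$ for a fixed unit vector $e$. Thus $u$ is a nondecreasing function of $e\cdot x$. Its limits are stable constant solutions, and so they equal $\pm1$ by (1.2). The first claim follows from (W).

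A limit of $u(x_k+\cdot)$ has zero excess by Fatou's lemma, and its modulus at the origin is at most $1-\delta_0$. The second claim follows from the first. ∎

## 3 The Interface

In this section, in Subsection 4.1 and in the appendices, we assume that $n=3$ and $f$ is balanced. We also assume that $\epsilon$ is small and that a bad point exists.

The symbol $o(1)$ denotes quantities that tend to $0$ as $\epsilon\to0$, uniformly with respect to all points and to the radii $\Lambda,R,R'$ introduced below. The constants $c,C$ do not depend on $\epsilon$ or on these radii.

Choose a maximal set of bad points with mutual distances at least $2/\epsilon$. By Lemma 2.2 it has $O(s^{1-\beta})=o(s)$ points in $B_s$ as $s\to\infty$. Given $\Lambda\ge100/\epsilon$, it therefore misses the annulus $\{s\le|x|\le s+13\Lambda\}$ for arbitrarily large $s$.

Let $\mathcal F\ne\emptyset$ consist of its points in such a ball $B_s$, and put
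$$N=\#\mathcal F,\qquad\rho(x)=\operatorname{dist}(x,\mathcal F),\qquad\Omega=\{3/\epsilon<\rho<10\Lambda\}.$$
No bad point lies within distance $1/\epsilon$ of $\Omega$. The number $N$ depends on $\Lambda$, but all our estimates are linear in $N$.

### 3.1 Construction and Curvature

Since $\int U'=2$ and $U'$ is bounded, the constant
$$\sigma=\int_{\mathbb R}\int_{\mathbb R^3}K(y-ze_3)\,y_1^2\,U'(y_3)U'(z)\,dy\,dz=\frac{2\pi}{\alpha^2-1}\iint|z-\tau|^{1-\alpha}U'(z)U'(\tau)\,dz\,d\tau$$
is finite. Polar coordinates in $(y_1,y_2)$ also give
$$\int_{\mathbb R}\int_{\mathbb R^3}K(y-ze_3)\,|y-ze_3|^2\,U'(y_3)U'(z)\,dy\,dz=(1+\alpha)\sigma<3\sigma.\tag{3.1}$$

Let $J_0=\{|U|\le1-\delta_0\}$ and $K_0(z)=K(z)\mathbf 1_{\{\delta_0\le|z|\le1/\delta_0\}}$. Define a function $b$ on $[-1,1]$ by
$$b(U(z))=\int_{\{y_3\in J_0\}}K_0(y-ze_3)\,y_1^2\,U'(y_3)\,dy\qquad\text{for }z\in J_0,$$
and by $b=0$ elsewhere. We fix $\delta_0\le1/10$ so small that $\sigma_0:=\int b\ge0.99\,\sigma$. Let $\Theta$ be the primitive of $b$ with $\Theta(\pm1)=\pm\sigma_0/2$.

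Choose a radial function $0\le\phi_1\in C_c^\infty(B_1)$ with $\int_{\mathbb R^2}\phi_1(x',0)\,dx'=1$. For a large constant $T$, fixed in Lemma 3.1, put
$$\phi=T^{-2}\phi_1(\cdot/T),\qquad v=\phi*\Theta(u),\qquad\Sigma=\{v=0\}\cap\Omega .$$

If $u=U(x_3)$, then $v=V(x_3)$ with $V$ nondecreasing. Since $\phi$ is even, $V(\min J_0)\le0\le V(\max J_0)$. Moreover $V'=\sigma_0+O(1/T)$ on $J_0$. Hence $V$ has exactly one zero, and this zero lies in $J_0$. We translate $U$ so that $V(0)=0$.

Every $p\in\Sigma$ lies within distance $T$ of a point of $Z$, and that point is good. By Lemma 2.4, $\Sigma$ is a smooth surface with normal $\mathbf n=\nabla v/|\nabla v|$. For each fixed $L$,
$$u(x)=U(\mathbf n(p)\cdot(x-p))+o(1)\qquad\text{in }C^1(B_L(p)),\tag{3.2}$$
and $\{v=0\}\cap B_L(p)$ is $o(1)$-close in $C^2$ to the tangent plane at $p$. In particular, the second fundamental form $A$ of $\Sigma$ is $o(1)$.

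The same compactness shows that $\mu(B_1(p))\ge c$ and $|Z\cap B_C(p)|\ge c$ for $p\in\Sigma$. It also shows that every point of $Z\cap\Omega$ lies within distance $C$ of $\{v=0\}$.

For subsets of $\Sigma$, we write $|\cdot|$ and $dp$ for the area. Lemma 2.2 implies
$$|\Sigma\cap\{\rho\le s\}|+\mu(\{\rho\le s\})\le CNs^{3-\beta}\qquad(s\ge1).\tag{3.3}$$

The curvature of $\Sigma$ is controlled by the local excess density
$$q_0(x)=\int_{B_{1/\delta_0}(x)}K|\nu_x-\nu_y|^2d\mu_y .$$

**Lemma 3.1.** *There are $T\ge1/\delta_0$ and a function $0\le\Phi(p,x)\le C\mathbf 1_{\{|x-p|<3T\}}$ such that, for small $\epsilon$,*
$$\sigma|A(p)|^2\le\int\Phi(p,x)\,q_0(x)\,d\mu_x\quad(p\in\Sigma),\qquad\int_\Sigma\Phi(p,x)\,dp\le1.02\quad(x\in\mathbb R^3).$$

The proof is given in Appendix A.

### 3.2 Patches and Their Scales

The following quantities are defined at points with $10/\epsilon<\rho<4\Lambda$. For such points $B_{\rho(x)/2}(x)\subset\Omega$, so the boundary of $\Sigma$ does not interfere.

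Time no longer occurs, and we write
$$t(x)=\min\{\operatorname{dist}(x,\Sigma),\rho(x)/4\}.$$
Lemma 2.3 gives
$$1-|u|\le C(1+t)^{-\alpha},\qquad|\nabla u|\le C(1+t)^{-1-\alpha}.\tag{3.4}$$

Let $\kappa=10^{-3}$. Fix a finite set of unit vectors such that every unit vector makes an angle at most $\kappa/3$ with one of them. A *patch* is a subset of $\Sigma$ that is the graph of a smooth function $g$ over an open disc in $e^\perp$, where $e$ belongs to this finite set, $|\nabla g|\le\kappa$, and $\mathbf n\cdot e>0$. The radius of a patch is that of its disc, and its center is the point above the center of the disc.

Two points $p,p'$ of a patch are joined in it by a path of length at most $(1+\kappa)|p-p'|$. A path in $\Sigma$ that starts in a patch stays in it for as long as it stays in the open cylinder over the disc.

Let $\Sigma_s(p)$ be the set of all $p'\in B_s(p)$ that lie in a common patch with $p$. Two patches over the same plane that contain $p$ agree over the intersection of their discs. Consequently
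$$p'\in\Sigma_s(p)\iff p\in\Sigma_s(p'),\qquad|\Sigma_s(p)|\le Cs^2.\tag{3.5}$$

We need two scales.

- For $p\in\Sigma$, the *flatness scale* $\ell(p)$ is the supremum of the radii $s\le\rho(p)/4$ of patches with center $p$.
- The *separation scale* $d(x)$ is the supremum of all $s\le\rho(x)/4$ such that $\Sigma\cap B_s(x)$ is empty, or lies in one patch whose cylinder contains $B_s(x)$.

The function $d$ is $1$-Lipschitz, and $d\le\ell$ on $\Sigma$. By Subsection 3.1, $d\ge M$ for some $M=M(\epsilon)$ that tends to $\infty$ as $\epsilon\to0$.

For each $p$ choose a patch $\Gamma_p$ with center $p$ and radius at least $0.9\,\ell(p)$. Then
$$y\in B_{\ell(p)/2}(p),\quad\operatorname{dist}(y,\Gamma_p)\le\frac{d(y)}{100}\qquad\Longrightarrow\qquad\Sigma\cap B_{d(y)/20}(y)\subset\Gamma_p.\tag{3.6}$$
Indeed, $d(y)\le1.5\,\ell(p)$. Each point of the set on the right is therefore joined to the point of $\Gamma_p$ nearest to $y$ by a path in $\Sigma$ of length at most $\ell(p)/10$. This path stays in the cylinder of $\Gamma_p$. In the situation of (3.6) we have $t(y)=\operatorname{dist}(y,\Gamma_p)$.

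**Lemma 3.2.**

(a) *If $\ell(p)<\rho(p)/4$, then $\int_{\Sigma_{1.1\ell(p)}(p)}|A|^2\ge c\,\ell(p)^{-\vartheta}$.*

(b) *If $C\le s\le\rho(p)/4$, then $|Z\cap B_s(p)|\ge cs^{2-\vartheta}$ and $|\Sigma\cap B_{2s}(p)|\ge cs^{2-\vartheta}$.*

*Proof.* (a) Choose $e$ within an angle $\kappa/3$ of $\mathbf n(p)$, and take the largest patch over $e^\perp$ with center $p$. Its radius $s$ is at most $\ell(p)$. Since it cannot be extended, $\sup|\nabla g|=\kappa$. Morrey's inequality and $|A|\le1$ give
$$(\kappa/2)^{2+\vartheta}\le Cs^{\vartheta}\int|D^2g|^{2+\vartheta}\le C\ell(p)^\vartheta\int_{\Sigma_{1.1\ell(p)}(p)}|A|^2.$$

(b) If $\ell(p)\ge s/20$, the patch $\Gamma_p$ shows that $|Z\cap B_s(p)|\ge cs^2$. Otherwise $s>20M$, and part (a) and Lemma 3.1 give $\mathcal E(B_{s/8}(p))\ge cs^{-\vartheta}$. By Lemma 2.2 and (2.4),
$$cs^{2-\vartheta}\le\mu(B_{s/2}(p))\le C|Z\cap B_s(p)|+Cs^{2-3\vartheta}.$$
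The last term is absorbed because $M$ is large. Finally, $|Z\cap B_s(p)|\le C|\Sigma\cap B_{2s}(p)|$ by Subsection 3.1. ∎

The presence of other layers near $p$ is measured by
$$\mathcal G(p)=\int_{Z\cap\mathcal C(p)}\frac{dy}{|y-p|^{4+\alpha}},$$
where
$$\mathcal C(p)=\Big\{y:\ \tfrac14d(p)\le|y-p|<\tfrac12\ell(p),\quad|\mathbf n(p)\cdot(y-p)|\ge\tfrac12|y-p|\Big\}.$$
Note that $\mathcal G\le Cd^{-1-\alpha}=o(1)$. We set
$$w=|A|^2+\mathcal G+d^{-2-\alpha-2\vartheta},\qquad m_p(s)=\min\Big\{1,\int_{\Sigma_s(p)}w\Big\}.$$
All error terms will be bounded by the function
$$E(p)=\rho(p)^{-1-\alpha}+\int_M^{\rho(p)/3}m_p(s)\,\frac{ds}{s^{3+\vartheta}},\qquad20/\epsilon<\rho(p)<3\Lambda .$$

**Lemma 3.3.** *We have $\ell(p)^{-1-\alpha}+d(p)^{-2-\alpha-2\vartheta}\le CE(p)$.*

*Proof.* Write $\ell=\ell(p)$ and $d=d(p)$. The bound for $\ell^{-1-\alpha}$ is clear if $\ell=\rho(p)/4$. Otherwise Lemma 3.2(a), integrated over $1.1\ell\le s\le1.3\ell$, gives $E(p)\ge c\ell^{-2-2\vartheta}\ge c\ell^{-1-\alpha}$. This also bounds the second term if $d\ge\ell/100$.

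Let $d<\ell/100$. By the definition of $d$, there is a point $p^*\in\Sigma\cap B_{2d}(p)$ outside $\Gamma_p$. Let $\bar p$ be a point of $\Gamma_p$ nearest to $p^*$, and put $z=|p^*-\bar p|\le2d$.

Consider any $p'\in\Gamma_p\cap B_{z/10}(\bar p)$. Then $|p'-p|<5d$, and hence $\ell(p')\ge80d$. Moreover $d(p')\le1.1z$, since otherwise a short path in $\Sigma$ would join $p'$ to $p^*$ and force $p^*\in\Gamma_p$. In particular $z\ge M/2$.

Since $p^*-\bar p$ is normal to $\Gamma_p$, it follows that $B_{z/10}(p^*)\subset\mathcal C(p')$. Lemma 3.2(b) gives $\mathcal G(p')\ge cz^{-2-\alpha-\vartheta}$. Integrating over $p'$, we obtain
$$m_p(5d)\ge cz^{-\alpha-\vartheta}\ge cd^{-\alpha-\vartheta}.$$
Integration over $5d\le s\le10d$ completes the proof. ∎

## 4 Standing Wave Problem

### 4.1 Stability and Area of the Interface

Let $400/\epsilon\le R'\le\Lambda/2$. Choose a maximal subset $S$ of $\Sigma\cap\{10/\epsilon\le\rho\le R'\}$ whose points have mutual intrinsic distances at least $1$. By (3.3), $\#S\le CNR'^3$. Put
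$$r(p)=\min\{\Lambda,\operatorname{dist}_\Sigma(p,S)\}.$$

Let $H:[0,\infty)\to[0,\infty)$ be Lipschitz, convex and nonincreasing, with $H(R')=1$ and $H(\Lambda)=0$. Denoting its right derivative by $H'$, we define on $\Sigma$
$$h=\min\{1,H(r)\},\qquad\lambda=|H'(r)|.$$
Then $h=1$ on $\{10/\epsilon\le\rho\le R'\}$, and $h=\lambda=0$ on $\{\rho\ge\frac32\Lambda\}$. By convexity,
$$\min\{1,H(r_1)\}-\min\{1,H(r_2)\}\le|H'(r_1)|\,(r_2-r_1)_+.\tag{4.1}$$

**Proposition 4.1.** *Let $\epsilon$ be sufficiently small. For all such $H$, and for $100/\epsilon\le R\le R'/4$,*
$$c\epsilon N+\int_{\Sigma\cap\{\rho>2R\}}h^2\big(|A|^2+cw\big)\le\frac{27}4\int_\Sigma\lambda^2+\int_{\Sigma\cap\{R/2<\rho\le2R\}}w+CNR^{-\gamma}.\tag{4.2}$$

The proof is given in Appendix B. The constant $27/4$ is not optimal. We only need it to be less than $7$.

**Proposition 4.2.** *Let $\epsilon$ be as in Proposition 4.1. For $R'\le s\le\Lambda/2$,*
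$$|\{r<s\}|\le C(R')\,Ns^2 .$$

*Proof.* Take $H(\tau)=(2s-\tau)_+^4/(2s-R')^4$. Then $H\le16$ and $(H^2)''=\frac72H'^2$.

Let $p\in\Sigma$ satisfy $\rho(p)>R'$ and $r(p)<\Lambda$. A path from $p$ to $S$ is within intrinsic distance $1$ of $S$ when it first meets $\{\rho=R'\}$. Almost minimizing paths therefore stay in the compact set $\Sigma\cap\{R'-2\le\rho\le2\Lambda\}$. Hence $p$ is joined to $S$ by a minimizing geodesic in this set.

Follow each geodesic issuing from $S$ for as long as it realizes the distance $r<\Lambda$ and remains in $\{\rho>R'/2\}$. These segments cover all the points $p$ just considered. They meet each other only at their endpoints.

On one segment, of length $l$, let $J\ge0$ be the Jacobian of geodesic polar coordinates. The Gauss curvature is at least $-\frac12|A|^2$. Thus $J(0)=0$ and
$$J'(\tau)\le1+\tfrac12\int_0^\tau|A|^2J.$$
Since $(H^2)'\le0$, integration by parts gives
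$$\int_0^l(H^2)''J\le\int_0^l(-H^2)'J'\le H(0)^2+\frac12\int_0^lH^2|A|^2J .$$

We integrate over the directions and sum over $S$. The sets $\Sigma\cap\{\rho\le R'\}$ and $\{H(r)>1\}$ lie in $\Sigma\cap\{\rho\le2R'\}$, whose area is at most $C(R')N$. Therefore
$$7\int_\Sigma\lambda^2\le C(R')N+\int_{\Sigma\cap\{\rho>R'/2\}}h^2|A|^2\le C(R')N+\frac{27}4\int_\Sigma\lambda^2,$$
where the second step is (4.2) with $R=R'/4$. Hence $\int\lambda^2\le C(R')N$. Since $\lambda\ge1/(4s)$ on $\{r<s\}$, the claim follows. ∎

### 4.2 Proof of the Main Result

*Proof of Theorem 1.1.*

**Part 3.** Suppose $f$ is not balanced. By (W) and Lemma 2.4, there is an $\epsilon>0$ for which every point of $Z$ is bad. A covering argument gives $|Z\cap B_{2R}|\le C(\epsilon)\mathcal E(B_{3R})$ for $R\ge1/\epsilon$. Lemma 2.2 and (2.4) then yield
$$\bar\mu(R)\le C(\epsilon)\,(R^{-2}+R^{-\alpha})\,\bar\mu(R).$$
Thus $\bar\mu(R)=0$ for large $R$. So $u$ is a stable constant solution, and $u\equiv\pm1$.

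**Part 1.** By Part 3 we may assume that $f$ is balanced. Suppose the assertion fails. By Lemmas 2.3 and 2.4, $Z\ne\emptyset$ and $\mathcal E(\mathbb R^3)>0$. Hence bad points exist for all small $\epsilon$. Fix such an $\epsilon$ for which Proposition 4.1 holds.

Let $R_j=4^jR_0$ for $0\le j\le k$, and let $R'=4R_k$. The parameters $R_0\ge100/\epsilon$, $k$ and $\Lambda$ will be chosen in this order. For $\Lambda\ge R'^2$ we use
$$H(\tau)=\Big(\log\frac{\Lambda/2}{1+\tau}\Big)_+\Big/\log\frac{\Lambda/2}{1+R'}.$$
Proposition 4.2 and a dyadic decomposition in $r$ give
$$\int_\Sigma\lambda^2\le\frac{C(R')N}{\log\Lambda}.$$

Put $X_j=N^{-1}\int_{\Sigma\cap\{R_j/2<\rho\le2R_j\}}w$. These shells are disjoint, and $h=1$ on each of them. So (4.2) with $R=R_j$ implies
$$c\epsilon+c\sum_{i=j+1}^kX_i\le X_j+CR_0^{-\gamma}+\frac{C(R')}{\log\Lambda},\qquad0\le j\le k.$$

Fix $R_0$ with $CR_0^{-\gamma}\le c\epsilon/4$. Given $k$, choose $\Lambda$ with $C(R')/\log\Lambda\le c\epsilon/4$. Then $X_j\ge c\epsilon/2$ for all $j$. The inequality for $j=0$, together with (3.3), now gives
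$$\tfrac12c^2\epsilon k\le X_0\le CR_0^3 .$$
This is false for large $k$.

**Part 2.** The function $\psi=\partial_{x_4}u>0$ solves the linearized equation. Hence
$$Q(\xi)=\tfrac12\iint K\psi_x\psi_y\Big(\frac{\xi_x}{\psi_x}-\frac{\xi_y}{\psi_y}\Big)^2\ge0,$$
and $u$ is stable. By Part 3, $f$ is balanced.

The limits $u^\pm=\lim_{x_4\to\pm\infty}u$ satisfy $u^-<u<u^+$ and are stable solutions in $\mathbb R^4$. Testing with $\xi(x')\zeta(x_4/R)$ and letting $R\to\infty$ shows that they are stable solutions of (1.3) in $\mathbb R^3$. By Part 1, $u^+$ is $1$ or a planar standing wave, and $u^-$ is $-1$ or a planar standing wave.

We now show that $u$ minimizes the energy, following the usual argument (see [4, Section 1.4]). The energy in a ball $B$ is
$$\tfrac14\iint_{(\mathbb R^4)^2\setminus(B^c)^2}K(u_x-u_y)^2+\int_BW(u),\qquad W'=-f,\quad W(\pm1)=0 .$$
Let $u^*$ minimize it among the functions with values in $[-1,1]$ that equal $u$ outside $B$. Then $u^*$ is continuous and solves the equation in $B$. By the strong maximum principle, $u^*$ cannot be touched from above by a solution that is strictly larger than $u$.

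It follows that $u^*<u^+$. This is immediate if $u^+\equiv1$. Otherwise we slide the translates of the wave $u^+$ down from $1$. Sliding $u(\cdot+\tau e_4)$ from $\tau=\infty$ to $\tau=0$ then gives $u^*\le u$. In the same way $u^*\ge u$.

Thus $u$ is a global minimizer. By Savin's theorem [24], for $1<\alpha<2$ and $n\le7$, global minimizers of this energy with a nondegenerate double-well potential $W$ depend on one variable only. Hence $u$ is a monotone function of one variable, and $\mathcal E(\mathbb R^4)=0$. By Lemma 2.4, $u$ is a planar standing wave. ∎

## Appendix A. Proof – Curvature Estimate

We prove Lemma 3.1. In this appendix the constants do not depend on $T$, and $\epsilon$ is small depending on $T$.

Choose coordinates with $p=0$ and $\mathbf n(p)=e_3$. By (3.2) and $U'>0$, the density of $\mu|_Z$ converges in $L^1_{\rm loc}$ to $\mathbf 1_{J_0}(x_3)U'(x_3)$ as $\epsilon\to0$. We have $|\nabla v(0)|=\sigma_0+O(1/T)$ and
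$$|A(0)|^2=|\nabla v(0)|^{-2}\sum_{i,j=1}^2(\partial_{ij}v(0))^2,\qquad\partial_{ij}v(0)=-\int_Z\partial_i\phi\;b(u)\,\nu^j\,d\mu,$$
where $\nu^j$ is the $j$-th component of $\nu$. For $i,j\in\{1,2\}$ define
$$Y_{ij}=\iint_{Z\times Z}\phi(x)K_0(x-y)\,(y_i-x_i)(\nu^j_y-\nu^j_x)\,d\mu_xd\mu_y,$$
$$\mathcal R_i(x)=\int_Z(\phi(x)+\phi(y))K_0(x-y)(y_i-x_i)\,d\mu_y-\partial_i\phi(x)\,b(u(x)).$$
Exchanging $x$ and $y$, we find
$$\partial_{ij}v(0)=Y_{ij}+\int_Z\mathcal R_i\,\nu^j\,d\mu,\qquad\int_Z\mathcal R_i\,d\mu=\partial_iv(0)=0.\tag{A.1}$$

**The main term.** For every unit vector $\xi\in\mathbb R^2\times\{0\}$,
$$\iint_{Z\times Z}\phi(x)K_0(x-y)(\xi\cdot(y-x))^2d\mu_xd\mu_y=V'(0)+o(1)=\sigma_0+O(1/T).$$
Take $\xi$ parallel to $(Y_{1j},Y_{2j},0)$, apply the Cauchy–Schwarz inequality, and sum over $j$. This gives
$$\sum_{i,j}Y_{ij}^2\le(\sigma_0+C/T)\int_Z\phi\,q_0\,d\mu.\tag{A.2}$$

**The remainder.** For $u=U(x_3)$, expand $\phi(y)$ around $x\in Z$. The terms that are odd in $y_i-x_i$ integrate to zero. By the definition of $b$, the remaining first order term is $\partial_i\phi(x)\,b(u(x))$. Since $|D^2\phi|\le CT^{-4}$, we get $|\mathcal R_i|\le CT^{-4}$ on $Z$. By (3.2), this bound persists for our solution $u$ when $\epsilon$ is small. Also $\mathcal R_i=0$ outside $B_{2T}$.

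The set $Z\cap B_{2T}$ lies in a box $P=[-2T,2T]^2\times[-C,C]\subset B_{3T}$, on which $|\nabla u|\ge c$. Let $\bar\nu$ be the mean of $\nu$ over $P$. The discrete Poincaré inequality on a grid of unit cubes gives
$$\int_P|\nu-\bar\nu|^2\le CT^2\iint_{(P\times P)\cap\{|x-y|<10\}}|\nu_x-\nu_y|^2dx\,dy\le CT^2\int_{B_{3T}}q_0\,d\mu .$$
By (A.1), $\mathcal R_i$ has mean zero. Therefore
$$\Big|\int_Z\mathcal R_i\,\nu^j\,d\mu\Big|^2\le CT^{-4}\int_{B_{3T}}q_0\,d\mu.\tag{A.3}$$

**Conclusion.** We combine (A.1)–(A.3), using $(a_1+a_2)^2\le(1+1/T)a_1^2+(1+T)a_2^2$. This proves the first inequality of the lemma with
$$\Phi(p,x)=\Big(\frac\sigma{\sigma_0}+\frac CT\Big)\phi(x-p)\mathbf 1_Z(x)+CT^{-3}\mathbf 1_{\{|x-p|<3T\}}.$$
In $B_{3T}(x)$ the surface is $o(1)$-close to a plane. If $x\in Z$, this plane passes within distance $C$ of $x$. Hence
$$\int_\Sigma\Phi(p,x)\,dp\le\frac{\sigma}{\sigma_0}+\frac CT+o(1),$$
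which is at most $1.02$ for large $T$ and small $\epsilon$. ∎

## Appendix B. Proof – Stability of the Interface

We prove Proposition 4.1 by estimating $\int I\,d\mu$ for a suitable test function $\eta$.

Let $\delta=10^{-5}$. A large constant $M_1$ and a small constant $\delta_1\le\delta/100$ will be fixed in Step 4, independently of $\epsilon$. The constants in Steps 1 and 3 do not depend on them.

### Step 1. The test function

Consider the tube $\mathcal T=\{R/2<\rho<3\Lambda,\ t<4\delta d\}$. For $x\in\mathcal T$, let $\bar x$ be a nearest point of $\Sigma$, chosen measurably. We extend $r$ to $\mathcal T$ by
$$\tilde r(x)=\inf\big\{r(p')+1.01|x-p'|:\ p'\in\Sigma\cap B_{d(x)/20}(x)\big\}.$$

Suppose $y\in\mathcal T$ satisfies the hypotheses of (3.6). The function $r$ is $1.001$-Lipschitz on $\Gamma_p$. A point $p'\in\Gamma_p$ with $|y-p'|\ge d(y)/20\ge1250\,t(y)$ therefore satisfies
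$$r(p')+1.01|y-p'|\ge r(\bar y)+0.009|y-p'|-1.001\,t(y)\ge r(\bar y)+1.01\,t(y).$$
So the infimum defining $\tilde r(y)$ may be taken over all of $\Gamma_p$. Consequently, for each $p$,
$$\tilde r\ \text{ is $1.01$-Lipschitz on }\ \big\{y\in\mathcal T\cap B_{\ell(p)/2}(p):\ \operatorname{dist}(y,\Gamma_p)\le d(y)/100\big\}.\tag{B.1}$$

To pass from integrals over $\mathcal T$ to integrals over $\Sigma$, we assign a probability measure $P_x$ on $\Sigma$ to each $x\in\mathcal T$.

- If $t(x)\le M_1$, then $P_x$ is the Dirac mass at $\bar x$.
- Otherwise $P_x$ is the normalized area on $\Sigma\cap B_{\kappa t(x)}(\bar x)$.

We call the points $p$ in the support of $P_x$ the *base points* of $x$. They satisfy $|x-p|\le2t(x)$. For every $j\ge0$,
$$\int_{\mathcal T\cap\{2^j\le1+t<2^{j+1}\}}P_x(dp)\,d\mu_x\le C2^{-j\alpha}\,dp.\tag{B.2}$$
This follows from (3.4). For $t\le M_1$ we use normal coordinates, whose Jacobian is $1+o(1)$. For $t>M_1$ we use that $P_x$ has density at most $Ct^{-2}$.

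Let $p$ be a base point of $x$, and let $p'\in\Sigma\cap B_{d(x)/20}(x)$. The chord $p'-\bar x$ makes an angle at most $2\kappa$ with the tangent plane at $\bar x$. Hence
$$|p-p'|\le\kappa t(x)+|\bar x-p'|\le1.002\,|x-p'|.$$
Thus $\tilde r(x)\ge r(p)$. With $\tilde h=\min\{1,H(\tilde r)\}$, we obtain
$$\tilde h(x)\le h(p),\qquad|H'(\tilde r(x))|\le\lambda(p).\tag{B.3}$$

Define
$$\zeta_1=\min\{1,(3-\rho/R)_+\},\qquad\zeta_2=\min\{1,(3-t/(\delta d))_+\},\qquad\eta=\max\{\zeta_1,\ \mathbf 1_{\mathcal T}\,\zeta_2\tilde h\}.$$
The function $\eta$ is Lipschitz. It equals $1$ on $\{\rho\le2R\}$ and vanishes on $\{\rho\ge\frac32\Lambda\}$.

On $\mathcal T\cap\{\rho<3R\}$ we have $\tilde r\le1+1.01t\le R'$, so $\tilde h=1$ there. It follows that
$$\eta=\tilde h\qquad\text{on }\mathcal T\cap\{t\le2\delta d\}.\tag{B.4}$$

We call a point with $R<\rho<2\Lambda$ *inner* if $t\le\delta_1d$, and *outer* otherwise. Note that $I=0$ wherever $\eta=0$.

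### Step 2. The cluster and the outer points

If $\rho(x)\le R$, then $\eta=1$ on $B_R(x)$. We use (2.2) with $\chi=\mathbf 1_{B_R(x)}$, together with (2.3). The balls of radius $1/\epsilon$ around the points of $\mathcal F$ are disjoint, and each has excess at least $\epsilon$. By (3.3),
$$\int_{\{\rho\le R\}}I\,d\mu\le-\tfrac12\epsilon N+CR^{-1-\alpha}\mu(\{\rho\le R\})\le-\tfrac12\epsilon N+CNR^{-\gamma}.\tag{B.5}$$

Now let $x$ be an outer point with $\eta(x)>0$. Then $t=t(x)>\delta_1M$ is large. We take $\chi=\mathbf 1_{B_{t/2}(x)}$ and distinguish two cases.

*Case $\eta(x)>\zeta_1(x)$.* Here $x\in\mathcal T$. Let $p$ be a base point of $x$. By (4.1), (B.1) and (B.3),
$$\eta_x-\eta_y\le C\big(h(p)/t+\lambda(p)\big)|x-y|\qquad\text{for }y\in B_{t/2}(x).$$
Then (2.2), (2.3) and (3.4) give
$$I(x)\le C\big(h(p)^2t^{-1-\alpha}+\lambda(p)^2\big).$$
We average with respect to $P_x$ and apply (B.2), noting that $t\ge\delta_1d(p)/2$. These points contribute at most
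$$C(\delta_1)\int_{\Sigma\cap\{\rho>3R/4\}}h^2d^{-1-2\alpha}+o(1)\int_\Sigma\lambda^2.$$

*Case $\eta(x)=\zeta_1(x)$.* Here $R<\rho(x)<3R$ and $\eta_x-\eta_y\le|x-y|/t$. The same estimates give $I(x)|\nabla u(x)|\le Ct^{-2-2\alpha}$. The points with $t\ge R/100$ contribute at most $CNR^{1-2\alpha}\le CNR^{-\gamma}$.

If $t<R/100$, Lemma 3.2(b) gives $|\Sigma\cap B_{3t}(x)|\ge ct^{2-\vartheta}$. The points $p$ of this set satisfy $h(p)=1$ and $d(p)+|x-p|\le C(\delta_1)t$. Therefore
$$t^{-2-2\alpha}\le C(\delta_1)\int_{\Sigma\cap\{\rho>3R/4\}}h(p)^2\big(d(p)+|x-p|\big)^{-4-2\alpha+\vartheta}\,dp .$$
Integration in $x$ produces the weight $d^{-1-2\alpha+\vartheta}=d^{-2-\alpha-2\vartheta}$.

Combining the two cases with Lemma 3.3, we obtain
$$\int_{\rm outer}I\,d\mu\le C(\delta_1)\int_{\Sigma\cap\{\rho>3R/4\}}h^2E+o(1)\int_\Sigma\lambda^2+CNR^{-\gamma}.\tag{B.6}$$

### Step 3. The interaction with the other layers

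Let $x$ be an inner point and $p$ a base point of $x$. Abbreviate
$$t=t(x),\qquad d=d(p),\qquad\ell=\ell(p),\qquad\Gamma=\Gamma_p,\qquad B=B_{\ell/2}(p).$$
Choose coordinates in which $p=0$ and $\Gamma=\{y_3=g(y')\}$, with $\mathbf n\cdot e_3>0$. Put $\omega(y)=\operatorname{sgn}(y_3-g(y'))$ on $B$, and
$$\chi(y)=\mathbf 1_B(y)\min\Big\{1,\Big(2-\frac{\operatorname{dist}(y,\Gamma)}{\delta\,d(y)}\Big)_+\Big\},\qquad q(x)=\int_{B_{10(t+T)}(x)}K|\nu_x-\nu_y|^2d\mu_y .$$
Then $q\ge q_0$. Moreover $\chi=1$ on $B_{\delta d/2}(p)$, which contains $B_{10(t+T)}(x)$. Outside $B_{\delta d/2}(p)$, the distances $|y-x|$ and $|y|$ are comparable.

We claim that $F=\int K(1-\chi_y)\nabla u_y\,dy$ satisfies
$$\nu_x\cdot F\le C\delta_1q(x)+Ct^2d^{-3-\alpha}+CE(p)-c\,\mathbf 1_{\{t\le1\}}\,\mathcal G(p).\tag{B.7}$$

Since $1-\chi$ vanishes near $\Gamma$ in $B$, we may replace $\nabla u$ by $\nabla(u-\omega)$ in $B$. The bound $|u|\le1$ gives $u-\omega=-\omega|u-\omega|$. Integrating by parts and using (2.3), we find
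$$\nu_x\cdot F\le-(3+\alpha)\int_B(1-\chi)|u-\omega|\,\frac{\omega\,\nu_x\cdot(y-x)}{|y-x|^{5+\alpha}}\,dy+\int_BK|u-\omega||\nabla\chi|\,dy+C\ell^{-1-\alpha}.\tag{B.8}$$
The last term is at most $CE(p)$ by Lemma 3.3.

We estimate the two integrals on the annuli $B_s\setminus B_{s/2}$, where $s$ ranges over
$$\mathcal D=\{2^{-j}\ell:\ j\ge1,\ 2^{-j}\ell\ge\delta d/2\}.$$
Since $m_p$ is nondecreasing and $M\le d\le\ell\le\rho(p)/4$,
$$\sum_{s\in\mathcal D}s^{-2-\vartheta}m_p(2s)\le CE(p).\tag{B.9}$$

*The cutoff term.* Let $y\in B$ with $\nabla\chi(y)\ne0$. By (3.6), $t(y)$ is comparable to $d(y)$. The vertical segment from $\Gamma$ to $y$ meets $Z$ only within distance $C$ of $\Gamma$. By (3.2), $u(y)$ therefore has the sign $\omega(y)$. Thus (3.4) gives $|u-\omega||\nabla\chi|\le Cd(y)^{-1-\alpha}$.

We integrate in $y_3$ and use that $1\le d(\cdot)\le Cs$ on $B_{2s}$. This yields
$$\int_{B_s}|u-\omega||\nabla\chi|\le C\int_{\Gamma\cap B_{2s}}d(p')^{-\alpha}\,dp'\le Cs^{2+2\vartheta}m_p(2s).$$
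Since $3+\alpha=4+3\vartheta$, the second integral in (B.8) is at most $CE(p)$ by (B.9).

*The unfavorable part of the first integral.* This part comes from the region between $\Gamma$ and the plane through $x$ with normal $\nu_x$. We show that, for $s\in\mathcal D$,
$$\int_{B_s}\big(\omega\,\nu_x\cdot(y-x)\big)_-\,dy\le Cs^4\Big[t^2s^{-2}+(1+t)^{1+\alpha}q(x)+s^\vartheta m_p(2s)\Big].\tag{B.10}$$

The vector $\mathbf n(p')$ is the normalization of an average of $\nu$ over $B_T(p')$, taken with respect to a probability measure bounded by $C\mu$. Hence
$$|\nu_x-\mathbf n(p')|^2\le C\int_{B_T(p')}|\nu_x-\nu_y|^2d\mu_y .$$
Write $D_s=\{|y'|<s\}$. Averaging over the part of $\Gamma$ above $D_{1+t}$ gives
$$\frac1{|D_{1+t}|}\int_{D_{1+t}}|\nu_x-\mathbf n|^2dy'\le C(1+t)^{1+\alpha}q(x).\tag{B.11}$$

The left side of (B.10) is always at most $Cs^4$. This proves (B.10) if $m_p(2s)=1$. By (B.11), it also proves (B.10) if $\nu_x\cdot e_3<1/2$.

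In the remaining case put $\psi(y')=\nu_x\cdot\big((y',g(y'))-x\big)$. Then
$$\nu_x\cdot(y-x)=\psi(y')+(\nu_x\cdot e_3)(y_3-g(y')).$$
So the integrand in (B.10) is at most $|\psi|$, and it vanishes unless $|y_3-g|\le2|\psi|$. The left side of (B.10) is therefore at most $Cs^2\sup_{D_s}\psi^2$.

We have
$$|\psi(0)|\le2t,\qquad|\nabla\psi|\le2|\nu_x-\mathbf n|,\qquad|D^2\psi|\le C|A|.$$
By Poincaré's inequality on dyadic discs, the means of $\nabla\psi$ over $D_{1+t}$ and over $D_s$ differ by at most $C\log(2s)\|D^2\psi\|_{L^2(D_s)}$. The planar embedding $W^{2,2}\subset L^\infty$ and (B.11) now give
$$\sup_{D_s}\psi^2\le Ct^2+Cs^2\big[(1+t)^{1+\alpha}q(x)+\log^2(2s)\,m_p(2s)\big].$$
This proves (B.10).

Multiply (B.10) by $s^{-5-\alpha}$ and sum over $\mathcal D$. Using $1+t\le3\delta_1d$ and (B.9), we obtain the first three terms on the right of (B.7).

*The favorable part of the first integral.* If $t>1$, we discard it. If $t\le1$, then $p=\bar x$, and $\nu_x=\mathbf n(p)+o(1)$ by (3.2). For $y\in Z\cap\mathcal C(p)$ we then have
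$$\chi(y)=0,\qquad|u-\omega|\ge\delta_0,\qquad\omega\,\nu_x\cdot(y-x)\ge|y|/3.$$
These points contribute at most $-c\,\mathcal G(p)$. This completes the proof of (B.7).

### Step 4. Summation over the inner points

Let $x$, $p$ and $\chi$ be as in Step 3. By (4.1), (B.1), (B.3) and (B.4),
$$\eta_x\le h(p),\qquad(\eta_x-\eta_y)_+\le1.01\,\lambda(p)|x-y|\quad\text{whenever }\chi(y)>0.$$
Fix $\delta_1$ such that $C\delta_1\le0.01$ in (B.7). Then (2.2) becomes
$$\begin{aligned}I(x)\le{}&1.01^2\lambda(p)^2\int K\chi_y|x-y|^2d\mu_y-0.49\,\eta_x^2q_0(x)\\&+Ch(p)^2\big(t^2d^{-3-\alpha}+E(p)\big)-c\,\mathbf 1_{\{t\le1\}}\,\eta_x^2\,\mathcal G(p).\end{aligned}$$
We integrate this inequality against $P_x(dp)\,d\mu_x$ and consider its four terms in turn.

*First term.* By (3.4) and (3.6), $\mu(\{\chi>0\}\cap B_s(x))\le Cs^2$ for $s\ge1$. So the integral in $y$ is bounded, and its part over $|x-y|>M_1$ is at most $CM_1^{1-\alpha}$. By (B.2), the points with $t>M_1$ contribute at most $CM_1^{-\alpha}\int\lambda^2$. For $t\le M_1$ and $|x-y|\le M_1$ we use normal coordinates, (3.2) and (3.1). In total, the first term contributes at most
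$$1.01^2\big((1+\alpha)\sigma+CM_1^{1-\alpha}+o(1)\big)\int_\Sigma\lambda^2\le3.061\,\sigma\int_\Sigma\lambda^2,$$
once $M_1$ is fixed large enough.

*Second term.* Suppose $\rho(p)>2R$, $h(p)>0$ and $|x-p|<3T$. Then $x$ is an inner point and $\tilde r(x)\le r(p)+4T$. By (4.1),
$$h(p)^2\le1.01\,\eta_x^2+C\lambda(p)^2.\tag{B.12}$$
Since $p$ is close to a good point, $\int_{B_{3T}(p)}q_0\,d\mu\le\epsilon$. Lemma 3.1 therefore implies
$$\sigma\int_{\Sigma\cap\{\rho>2R\}}h^2|A|^2\le1.04\int_{\rm inner}\eta^2q_0\,d\mu+o(1)\int_\Sigma\lambda^2 .$$

*Third term.* By (B.2) and $t\le d$, the factor $t^2$ integrates to at most $Cd^{2-\alpha}$. By Lemma 3.3, the third term contributes at most $C\int_{\Sigma\cap\{\rho>3R/4\}}h^2E$.

*Fourth term.* By (3.2), (B.12) and $\mathcal G=o(1)$, it contributes at most
$$-c\int_{\Sigma\cap\{\rho>2R\}}h^2\mathcal G+o(1)\int_\Sigma\lambda^2.$$

We add (B.5) and (B.6), and recall that $\int I\,d\mu\ge0$. Since $0.49/1.04>0.47$, we may keep $0.46\,\sigma|A|^2$ and assign the rest of the curvature term to $cw$. The last summand of $w$ is controlled by Lemma 3.3. The result is
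$$\tfrac12\epsilon N+\int_{\Sigma\cap\{\rho>2R\}}h^2\big(0.46\,\sigma|A|^2+cw\big)\le3.07\,\sigma\int_\Sigma\lambda^2+C\int_{\Sigma\cap\{\rho>3R/4\}}h^2E+CNR^{-\gamma}.\tag{B.13}$$

### Step 5. Absorption of the errors

For $p'\in\Sigma_s(p)$, inequality (4.1) gives $h(p)\le h(p')+2s\lambda(p)$. So either $h(p)\le4s\lambda(p)$, or $h\ge h(p)/2$ on all of $\Sigma_s(p)$. In both cases
$$h(p)^2m_p(s)\le4\int_{\Sigma_s(p)}h^2w+16s^2\lambda(p)^2.$$

If $\rho(p)>3R/4$ and $s\le\rho(p)/3$, then $\rho>R/2$ on $\Sigma_s(p)$. We integrate in $p$ and $s$, using Fubini's theorem and (3.5). For the term $\rho^{-1-\alpha}$ in $E$ we use (3.3). This gives
$$\int_{\Sigma\cap\{\rho>3R/4\}}h^2E\le CNR^{-\gamma}+CM^{-\vartheta}\int_{\Sigma\cap\{\rho>R/2\}}\big(h^2w+\lambda^2\big).$$

Insert this into (B.13). Since $M^{-\vartheta}=o(1)$, the integral of $h^2w$ over $\{\rho>2R\}$ is absorbed on the left. We divide by $0.46\,\sigma$ and note that $3.07/0.46<27/4$. For small $\epsilon$ this yields (4.2). ∎

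## References

[1] F. Achleitner, C. Kuehn, Traveling waves for a bistable equation with nonlocal-diffusion, arXiv:1312.6304.

[2] L. Ambrosio, X. Cabré, Entire solutions of semilinear elliptic equations in $\mathbb R^3$ and a conjecture of De Giorgi, *J. Amer. Math. Soc.* 13 (2000).

[3] X. Cabré, E. Cinti, Sharp energy estimates for nonlinear fractional diffusion equations, *Calc. Var. PDE* 49 (2014).

[4] X. Cabré, E. Cinti, J. Serra, Stable solutions to the fractional Allen–Cahn equation in the nonlocal perimeter regime, arXiv:2111.06285.

[5] X. Cabré, Y. Sire, Nonlinear equations for fractional Laplacians, I, *Ann. Inst. H. Poincaré C* 31 (2014); II, *Trans. Amer. Math. Soc.* 367 (2015).

[6] P. Castillon, An inverse spectral problem on surfaces, *Comment. Math. Helv.* 81 (2006).

[7] H. Chan, S. Dipierro, J. Serra, E. Valdinoci, Nonlocal approximation of minimal surfaces: optimal estimates from stability, arXiv:2308.06328.

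[8] H. Chan, X. Fernández-Real, A. Figalli, E. Florit-Simon, J. Serra, Stable solutions of the Allen–Cahn equation in dimension three are one-dimensional, arXiv:2609.30194.

[9] H. Chan, X. Fernández-Real, A. Figalli, J. Serra, Global stable solutions to the free boundary Allen–Cahn and Bernoulli problems in 3D are one-dimensional, preprint (2025).

[10] A. Chmaj, Existence of traveling waves in the fractional bistable equation, *Arch. Math.* 100 (2013).

[11] E. Cinti, J. Serra, E. Valdinoci, Quantitative flatness results and BV-estimates for stable nonlocal minimal surfaces, *J. Differential Geom.* 112 (2019).

[12] J. Dávila, M. del Pino, J. Wei, Nonlocal $s$-minimal surfaces and Lawson cones, arXiv:1402.4173.

[13] M. del Pino, M. Kowalczyk, J. Wei, On De Giorgi's conjecture in dimension $N\ge9$, *Ann. of Math.* 174 (2011).

[14] A. Figalli, J. Serra, On stable solutions for boundary reactions: a De Giorgi-type result in dimension $4+1$, *Invent. Math.* 219 (2020).

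[15] N. Ghoussoub, C. Gui, On a conjecture of De Giorgi and some related problems, *Math. Ann.* 311 (1998).

[16] C. Gui, Q. Li, Some energy estimates for stable solutions to fractional Allen–Cahn equations, *Calc. Var. PDE* 59 (2020).

[17] C. Gui, M. Zhao, Traveling wave solutions of Allen–Cahn equation with a fractional Laplacian, *Ann. Inst. H. Poincaré C* 32 (2015).

[18] Y. Liu, T. Luo, K. Wang, J. Wei, Y. Wei, K. Wu, Stable De Giorgi conjecture of the Allen–Cahn equation in $\mathbb R^3$, arXiv:2609.21680.

[19] Y. Liu, K. Wang, J. Wei, K. Wu, On Dancer's conjecture for stable solutions with sign-changing nonlinearity, *Proc. Amer. Math. Soc.* 152 (2024).

[20] OpenAI, A positive resolution of De Giorgi's conjecture in dimension eight, preprint (2026), github.com/openai/math.

[21] G. Palatucci, O. Savin, E. Valdinoci, Local and global minimizers for a variational energy involving a fractional norm, *Ann. Mat. Pura Appl.* 192 (2013).

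[22] A. V. Pogorelov, On the stability of minimal surfaces, *Soviet Math. Dokl.* 24 (1981).

[23] O. Savin, Regularity of flat level sets in phase transitions, *Ann. of Math.* 169 (2009).

[24] O. Savin, Rigidity of minimizers in nonlocal phase transitions, *Anal. PDE* 11 (2018).

[25] Y. Sire, E. Valdinoci, Fractional Laplacian phase transitions and boundary reactions: a geometric inequality and a symmetry result, *J. Funct. Anal.* 256 (2009).

[26] P. Sternberg, K. Zumbrun, Connectivity of phase boundaries in strictly convex domains, *Arch. Ration. Mech. Anal.* 141 (1998).

[27] R. Tsiamis, Stable $s$-minimal cones in $\mathbb R^3$ are flat for $s$ close to zero, arXiv:2608.21340.

[28] K. Wang, J. Wei, Second order estimate on transition layers, *Adv. Math.* 358 (2019).
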